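# Sharp bounds for the maximal directional Hilbert transform in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every set of $N$ directions in the plane, the maximal directional Hilbert transform has norm comparable to $\sqrt{\log N}$ from $L^2$ to $L^{2,\infty}$, and on $L^p$ for each $2<p<\infty$. For general Mikhlin multipliers we prove the same upper bounds up to a power of $\log\log N$. This establishes a conjecture of Demeter and Di Plinio in a stronger form.

## 1. Introduction

Let $U\subset S^1$ consist of $N\ge2$ directions. The maximal directional Hilbert transform and its maximally truncated version are
$$H_Uf(z)=\max_{u\in U}\Big|\frac1\pi\,\mathrm{p.v.}\!\int f(z-tu)\frac{dt}t\Big|,\qquad H_U^*f(z)=\max_{u\in U}\sup_{\varepsilon>0}\Big|\frac1\pi\int_{|t|>\varepsilon} f(z-tu)\frac{dt}t\Big|.$$
More generally, let $m$ be a Mikhlin multiplier on $\mathbb R$, so that $|m^{(j)}(\tau)|\le C_j|\tau|^{-j}$ for $j\geq 0$. Let $T_u$ have symbol $m(\zeta\cdot u)$, and put $T_Uf=\max_{u\in U}|T_uf|$.

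### Previous results

Karagulyan [12] proved that $\|H_U\|_{L^2\to L^{2,\infty}}\gtrsim\sqrt{\log N}$ for every $U$. Łaba, Marinelli and Pramanik [14] proved the same lower bound on $L^p$, $1<p<\infty$.

For arbitrary $U$ the best known upper bound was $O(\log N)$. It is due to Demeter [4] on $L^2$, where it is sharp, and to Demeter and Di Plinio [5] on $L^p$, $p>2$. Better bounds were known for special sets:

- For lacunary sets of finite order, the $L^p$ norm of $H_U$ is $O(\sqrt{\log N})$ [5, 6].
- For equispaced sets, and more generally Vargas sets, [5] bounds the weak $L^2$ norm of $H_U$ by $\sqrt{\log N}(\log\log N)^6$ and its $L^p$ norm by $(\log N)^{1-1/p}(\log\log N)^{C_p}$.

Demeter and Di Plinio conjectured that, for all $U$ and $m$ and for $2<p<\infty$,
$$\|T_U\|_{L^2\to L^{2,\infty}}\lesssim\sqrt{\log N}(\log\log N)^C,\qquad \|T_U\|_{L^p\to L^p}\lesssim_p(\log N)^{1-1/p}(\log\log N)^{C_p}.\tag{1}$$
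They expected the exponent $1-1/p$ to be sharp. The October 2026 survey [7, §4] records the weak-type problem as open even for the Hilbert transform.

### New results

**Theorem A.** *For every set $U$ of $N\ge2$ directions and every $2<p<\infty$,*
$$\|H_U^*f\|_{L^{2,\infty}}\le C\sqrt{\log N}\,\|f\|_2,\qquad \|H_U^*f\|_p\le C_p\sqrt{\log N}\,\|f\|_p .$$
*Consequently, by* [12, 14], *every such $U$ satisfies*
$$\|H_U\|_{L^2\to L^{2,\infty}}\approx\sqrt{\log N},\qquad \|H_U\|_{L^p\to L^p}\approx_p\sqrt{\log N}.$$

**Theorem B.** *There is an absolute constant $\kappa$ such that, for every Mikhlin multiplier $m$, every set $U$ of $N\ge16$ directions and every $2<p<\infty$,*
$$\|T_U\|_{L^2\to L^{2,\infty}}+\|T_U\|_{L^p\to L^p}\le C_{m,p}\sqrt{\log N}\,(\log\log N)^\kappa .$$

Thus (1) holds, and the correct exponent on $L^p$ is $1/2$ rather than $1-1/p$. Theorem A is new even for equispaced directions. We do not know whether the iterated logarithm can be removed for every $m$.

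### Method

Our starting point is the work of Guo, Roos, Seeger and Yung [10], who obtained $\sqrt{\log N}$ bounds for Hilbert transforms along families of nonflat curves. Lines are excluded there. Their key step [10, Theorem 4.1], which builds on [9], combines the exponential good-$\lambda$ inequality of Chang, Wilson and Wolff with a comparison of each operator to a truncation of one fixed operator.

For Theorem A we make such a comparison on each block of consecutive directions, with a splitting reminiscent of [1]. We then expand the square of the adjoint, as in the Kolmogorov–Seliverstov–Plessner argument. The new observation is that the cross term has lower order. This follows from a product BMO estimate in each frequency sector, together with a good-$\lambda$ inequality derived from the induction hypothesis.

For Theorem B we use the argument of [10] directly on chains of dyadic intervals. The same BMO mechanism controls the interactions between chains. No time-frequency analysis is needed.

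### Conventions

We write $z=(x,y)$ for points and $\zeta=(\xi,\eta)$ for frequencies, with $\hat f(\zeta)=\int f(z)e^{-iz\cdot\zeta}dz$. The operator with symbol $b$ is $b(D)$. We write $M_x,M_y$ for the one-variable Hardy–Littlewood maximal operators, and $\mathbf M=M_xM_y$.

For $u\neq0$, let $P_{u,s}$ be the Poisson average along $u$, with symbol $e^{-s|\zeta\cdot u|}$. For a finite set $U$ of nonzero vectors, put
$$\mathcal T_Uf=\max_{u\in U}\sup_{s>0}|P_{u,s}T_uf|.$$
Then $T_Uf\le\mathcal T_Uf$ almost everywhere.

Implicit constants may depend on finitely many Mikhlin constants of $m$, but never on the directions. Dependence on $p$ is displayed, and the exponent in $p^C$ is absolute. We use the vector-valued Calderón–Zygmund theorem, the Fefferman–Stein and Littlewood–Paley inequalities, and the Marcinkiewicz multiplier theorem. Their constants are $O(p^C)$ for $2\le p<\infty$; see [8, Chapters 5–6].

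## 2. Two general lemmas

The first lemma is a good-$\lambda$ argument in the style of Hunt [11], applied to all directions at once.

**Lemma 1.** *Suppose that $A\ge1$ and $|\{\mathcal T_Uf>\lambda\}|\le A^2\lambda^{-2}\|f\|_2^2$ for all $f\in L^2$ and $\lambda>0$. Then $\|\mathcal T_U\|_{L^p\to L^p}\le C_pA$ for $2<p<\infty$.*

*Proof.* The kernel $K_s$ with symbol $m(\tau)e^{-s|\tau|}$ satisfies the standard estimates
$$|K_s(t)|\lesssim(s+|t|)^{-1},\qquad |\partial_tK_s(t)|+|\partial_sK_s(t)|\lesssim(s+|t|)^{-2}.$$
Let $f\in L^2$ be a Borel function with $|f|\le1$. Define $P_{u,s}T_uf(z)=\int K_s(t)f(z-tu)\,dt$ pointwise. Set $\mathcal T_Uf=\infty$ on the null set where one of these integrals fails to converge absolutely. Let $\Omega=\{\mathcal T_Uf>\lambda\}$. We claim that
$$\mathcal T_Uf\le\lambda+C+2\,\mathcal T_U(f1_\Omega)\quad\text{a.e.}\tag{2}$$

Fix $u\in U$. For almost every $z$, the function $f$ is square integrable on the line $z+\mathbb Ru$, and $\delta=\inf\{|t|:z+tu\notin\Omega\}$ is finite.

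If $s\ge\delta$, choose $|t|\le2s$ with $z+tu\notin\Omega$. Since $\|\partial_tK_s\|_1\lesssim1/s$, comparison with this point gives $|P_{u,s}T_uf(z)|\le\lambda+C$.

If $s<\delta$, then $f1_{\Omega^c}$ vanishes at $z-tu$ for $|t|<\delta$. Hence
$$|(P_{u,s}-P_{u,\delta})T_u(f1_{\Omega^c})(z)|\lesssim\delta\int_{|t|\ge\delta}t^{-2}\,dt\lesssim1 .$$
The same difference applied to $f1_\Omega$ is at most $2\mathcal T_U(f1_\Omega)(z)$. Together with the case $s=\delta$, this proves (2).

By (2) and the hypothesis,
$$|\{\mathcal T_Uf>\lambda+C+4A\}|\le|\{\mathcal T_U(f1_\Omega)>2A\}|\le\tfrac14|\{\mathcal T_Uf>\lambda\}|.$$
Iteration from $\lambda=A$ gives $|\{\mathcal T_Uf>tA\}|\lesssim e^{-ct}\|f\|_2^2$ for $t\ge1$. Using the hypothesis for $t<1$, we see that $\mathcal T_U$ has restricted weak type $(p,p)$ with constant $C_pA$ for every $2\le p<\infty$. Marcinkiewicz interpolation finishes the proof. ∎

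A *sector* is a set $\Sigma=\{\zeta:\zeta\cdot u_1>0,\ \zeta\cdot u_2>0\}$ with $u_1,u_2$ linearly independent. Put
$$\Sigma^*=\{\nu:\zeta\cdot\nu\ge0\text{ for all }\zeta\in\Sigma\},\qquad \mathcal S_\Sigma=\{h:\hat h\in C_c^\infty(\Sigma)\}.$$
Every $h\in\mathcal S_\Sigma$ is entire, and $h(\cdot+i\nu)$ has Fourier transform $e^{-\zeta\cdot\nu}\hat h(\zeta)$.

Part (b) of the next lemma is a form of the product John–Nirenberg inequality of Chang and Fefferman [2]. Product BMO was applied to conical projections in [5].

**Lemma 2.** *The following hold uniformly over all sectors $\Sigma$.*

*(a) For any finite family $h_j\in\mathcal S_\Sigma$,*
$$\Big\|\max_j\sup_{\nu\in\Sigma^*}|h_j(\cdot+i\nu)|\Big\|_1\lesssim\big\|\max_j|h_j|\big\|_1 .$$

*(b) Suppose that $F\in L^2$ has spectrum in $\overline\Sigma$ and that $|\langle h,F\rangle|\le B\|h\|_1$ for all $h\in\mathcal S_\Sigma$. Then*
$$\|F\|_p\lesssim p^CB^{1-2/p}\|F\|_2^{2/p},\qquad 2\le p<\infty .$$

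*Proof.* Both statements are invariant under linear changes of variables, so we take $\Sigma=(0,\infty)^2$.

(a) The function $|h_j|^{1/2}$ is bounded and subharmonic in each variable on the product of two upper half-planes. It is therefore dominated by its double Poisson integral. Thus $|h_j(z+i\nu)|^{1/2}\lesssim\mathbf M(\max_k|h_k|^{1/2})(z)$, and the $L^2$ bound for $\mathbf M$ gives (a).

(b) Choose $\psi$ with $\hat\psi\in C_c^\infty(1/2,2)$ and $\sum_k|\hat\psi(2^k\tau)|^2=1$ for $\tau>0$. For a dyadic interval $I=[a,a+\ell)$ put $\psi_I(x)=\ell^{-1/2}\psi((x-a)/\ell)$. For a dyadic rectangle $R=I\times J$ put $\psi_R=\psi_I\otimes\psi_J$. The $\psi_R$ form a Parseval frame for the $L^2$ functions with spectrum in $\overline\Sigma$.

We use the standard inequality
$$\Big\|\sum_Rc_R\psi_R\Big\|_p\lesssim p^C\|S(c)\|_p,\qquad S(c)=\Big(\sum_R|c_R|^2\frac{1_R}{|R|}\Big)^{1/2},\tag{3}$$
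for $p=1$ and for $2\le p<\infty$. It is the Hilbert-space-valued form of the one-variable synthesis inequality [16], applied in each variable in turn. The polynomial dependence on $p$ follows by duality from the Calderón–Zygmund theorem.

Let $c_R=\langle F,\psi_R\rangle$. Take finitely many rectangles contained in a set $\Omega$, and let $h=\sum c_R\psi_R$ be the sum over them. By (3) with $p=1$ and Cauchy–Schwarz,
$$\sum|c_R|^2=\langle h,F\rangle\lesssim B|\Omega|^{1/2}\Big(\sum|c_R|^2\Big)^{1/2}.$$
Therefore $\sum_{R\subset\Omega}|c_R|^2\lesssim\min(B^2|\Omega|,\|F\|_2^2)$.

Let $p>2$ and $q=(p/2)'$. If $w\ge0$ and $\|w\|_q=1$, then $\|\mathbf Mw\|_q\le Cp^2$, and so
$$\begin{aligned}\int S(c)^2w&\le\int_0^\infty\sum_{R\subset\{\mathbf Mw>t\}}|c_R|^2\,dt\\&\lesssim\int_0^\infty\min\big(B^2(Cp^2/t)^q,\|F\|_2^2\big)\,dt\lesssim p^3B^{2-4/p}\|F\|_2^{4/p}.\end{aligned}$$
Take the supremum over $w$ and apply (3). ∎

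## 3. Proof of Theorem A

From now on we parametrize directions by their slopes, $u=(1,v)$, and write $P_{v,s}$ and $T_v$ accordingly. For $\eta>0$ put $\theta=-\xi/\eta$, so that
$$\xi+v\eta=\eta(v-\theta).$$
An interval $\omega=[a,b)$ determines the sector $\Sigma_\omega=\{\eta>0,\ a<\theta<b\}$. Let $Q_\omega$ be the Fourier projection onto it.

For $s,t>0$, let $W_{v,s,t}$ have symbol
$$1_{\{\eta>0,\ \theta<v\}}\,e^{-s(\xi+v\eta)-t\eta},$$
and put $\mathcal W_Vf=\max_{v\in V}\sup_{s,t>0}|W_{v,s,t}f|$. Let $A(N)$ be the least constant such that
$$\int_G\mathcal W_Vf\le A(N)|G|^{1/2}\|f\|_2$$
whenever $\#V\le N$, $|G|<\infty$ and $f\in L^2$. It is positive and nondecreasing in $N$, and it is finite by the Hardy–Littlewood theorem.

**Step 1: an $L^4$ bound.** Let $\mathcal T_V^+$ be the operator $\mathcal T_U$ with $m=1_{(0,\infty)}$ and $U=\{(1,v):v\in V\}$.

If $f$ has spectrum in $\{\eta\geq 0\}$, letting $t\to0$ gives $\mathcal T_V^+f\le\mathcal W_Vf$. The half-plane $\{\eta<0\}$ reduces to this case by the reflection $y\mapsto-y$, which replaces $V$ by $-V$. Hence
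$$\|\mathcal T_V^+\|_{L^2\to L^{2,\infty}}\lesssim A(N).\tag{4}$$
Conversely, $\mathcal W_Vf\lesssim M_y\mathcal T_V^+(1_{\eta>0}(D)f)$. Lemma 1 therefore gives
$$\|\mathcal W_Vf\|_4\lesssim A(N)\|f\|_4\qquad(\#V\le N).\tag{5}$$

**Step 2: a recursion.** We prove that
$$A(N^2)^2\le2A(N)^2+CA(N)^{3/2}.\tag{6}$$

Write $A=A(N)$ and let $\#V\le N^2$. Divide $V$ into consecutive blocks $V_1<\dots<V_J$, with $J\le N$ and $\#V_j\le N$. Put $a_j=\min V_j$, choose $a_{J+1}>\max V$, and let $\Sigma_j$ and $Q_j$ correspond to $[a_j,a_{j+1})$. Comparing symbols gives the exact identity
$$W_{v,s,t}=W_{a_j,\,s,\,t+s(v-a_j)}+W_{v,s,t}Q_j\qquad(v\in V_j).\tag{7}$$

To linearize the supremum, take measurable functions $v(z)\in V$ and $s(z),t(z)>0$ with finitely many values, and a function $g$ with $|g|\le1_G$. It suffices to bound the $L^2$ norm of the function $\Phi$ defined by
$$\langle f,\Phi\rangle=\int g(z)\,W_{v(z),s(z),t(z)}f(z)\,dz .$$
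Let $G_j=\{z\in G:v(z)\in V_j\}$. By (7), $\Phi=\Phi_0+\sum_jF_j$, where $\Phi_0$ comes from the first term of (7) and
$$\langle f,F_j\rangle=\int_{G_j}g(z)\,W_{v(z),s(z),t(z)}Q_jf(z)\,dz .$$

The function $\Phi_0$ involves only the slopes $a_1,\dots,a_J$, so $\|\Phi_0\|_2\le A|G|^{1/2}$. Likewise $\|F_j\|_2\le A|G_j|^{1/2}$. The $F_j$ are orthogonal because $F_j=Q_jF_j$. Thus
$$\|\Phi\|_2^2\le2A^2|G|+2\sum_j|\langle\Phi_0,F_j\rangle|.\tag{8}$$

Let $h\in\mathcal S_{\Sigma_j}$. If $k\le j$, then $W_{a_k,s,t}h=0$. If $k>j$, then $W_{a_k,s,t}h=h(\cdot+i\nu)$ with $\nu=(s,sa_k+t)\in\Sigma_j^*$. Since $|g|\le1$, Lemma 2(a) gives
$$|\langle h,Q_j\Phi_0\rangle|=|\langle h,\Phi_0\rangle|\lesssim\|h\|_1 .$$
Lemma 2(b) now yields $\|Q_j\Phi_0\|_4\lesssim\|Q_j\Phi_0\|_2^{1/2}$. Using (5), Hölder's inequality and the disjointness of the sectors, we obtain
$$\begin{aligned}\sum_j|\langle\Phi_0,F_j\rangle|&\le\sum_j\int_{G_j}\mathcal W_{V_j}(Q_j\Phi_0)\lesssim A\sum_j\|Q_j\Phi_0\|_2^{1/2}|G_j|^{3/4}\\&\le A\,\|\Phi_0\|_2^{1/2}|G|^{3/4}\le A^{3/2}|G|.\end{aligned}$$
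With (8), this proves (6).

**Step 3: conclusion.** Put $b_k=\max\{1,\,2^{-k}A(2^{2^k})^2\}$. By (6),
$$b_{k+1}\le(1+C2^{-k/4})\,b_k .$$
So $(b_k)$ is bounded, and monotonicity gives $A(N)\lesssim\sqrt{\log N}$ for $N\geq 2$.

By (4) and Lemma 1, $\mathcal T_V^+$ satisfies both bounds of Theorem A. Complex conjugation gives the same bounds for $m=1_{(-\infty,0)}$. They therefore hold for $m=1$ and for $m=-i\operatorname{sgn}$.

For these last two multipliers, $\mathcal T_U$ depends only on the lines spanned by the vectors of $U$. After a rotation none of these lines is vertical, so the bounds hold for every $U$.

Finally, the truncated Hilbert kernel differs from the conjugate Poisson kernel by at most a constant times the Poisson kernel. Hence
$$H_U^*f\le\mathcal T_U^{\,m=-i\operatorname{sgn}}f+C\,\mathcal T_U^{\,m=1}|f|,$$
and Theorem A follows. ∎

The case $m=1$ also recovers Katz's weak-type theorem for directional averages [13], which we have not used.

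## 4. Estimates from the Chang–Wilson–Wolff inequality

Identity (7) is not available for general $m$. In its place we use the argument of [10, §4].

Let $\Delta_k$ have symbol $\varphi(2^{-k}\eta)$, where $\varphi\in C_c^\infty(1/2,2)$ and $\sum_k\varphi(2^{-k}\eta)=1$ for $\eta>0$. The next lemma is the reduction used in [9, 10], with explicit dependence on $p$.

**Lemma 3.** *If $F_1,\dots,F_L\in L^2$ have spectrum in $\{\eta\ge0\}$ and $2\le p<\infty$, then*
$$\big\|\max_j|F_j|\big\|_p\lesssim p^C\sqrt{\log2L}\,\Big\|\Big(\sum_k\max_j|\Delta_kF_j|^2\Big)^{1/2}\Big\|_p .$$

*Proof.* We work on each vertical line. Let $\mathbb D_l$ be the dyadic martingale differences at scale $2^{-l}$. Let $S_d$ and $M_d$ be the dyadic square function and maximal function. The Chang–Wilson–Wolff inequality [3], in the form of [10, Proposition 3.1], states that
$$|\{|F|>4\lambda,\ S_dF\le\varepsilon\lambda\}|\le Ce^{-c/\varepsilon^2}|\{M_dF>\lambda\}|$$
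for $F\in L^2\cap L^\infty$ and $0<\varepsilon<1/2$.

Put $X=\ell^\infty_L$. Apply this inequality to each coordinate of an $X$-valued function $F$, with $\varepsilon$ a small multiple of $(\log2L)^{-1/2}$. Summing over the coordinates and integrating against $\lambda\,d\lambda$ gives
$$\|F\|_{L^2(X)}^2\lesssim\log(2L)\,\big\|\max_jS_dF_j\big\|_2^2\le\log(2L)\sum_l\|\mathbb D_lF\|_{L^2(X)}^2 .\tag{9}$$

Let $\tilde\Delta_k$ have symbol $\tilde\varphi(2^{-k}\eta)$, where $\tilde\varphi\in C_c^\infty(1/4,4)$ equals $1$ on $[1/2,2]$. Schur's test shows that $\mathbb D_l\tilde\Delta_k$ has norm $O(2^{-|k-l|/2})$ on $L^2(X)$. Indeed, for $l\ge k$, smoothness makes both Schur integrals $O(2^{k-l})$. For $l<k$, the kernel of $\tilde\Delta_k$ is the derivative of a Schwartz function, and averaging it over dyadic intervals gives Schur integrals $O(2^{l-k})$ and $O(1)$.

By (9), the map $(G_k)\mapsto\sum_k\tilde\Delta_kG_k$ on finite sequences has norm $O(\sqrt{\log2L})$ from $L^2(\ell^2(X))$ to $L^2(X)$. The derivative of its kernel has operator norm $O(|y|^{-2})$. The vector-valued Calderón–Zygmund theorem extends the bound to $L^p$ with a factor $O(p^C)$. Take $G_k=(\Delta_kF_j)_j$ and pass to the limit. ∎

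Call a symbol $b$ *of type $\ell$* if it vanishes outside $\{\eta>0,\ |\theta|\le2\ell\}$, is smooth on $\{\eta>0\}$, and satisfies
$$|\partial_\xi^i\partial_\eta^jb|\le C_{ij}(\ell\eta)^{-i}\eta^{-j}$$
with uniform constants. Then $b(\zeta)\tilde\varphi(2^{-k}\eta)$ is a bump function adapted to an axis-parallel rectangle centered at the origin. Hence
$$|b(D)\Delta_kf|\lesssim\mathbf M\Delta_kf .\tag{10}$$

Fix a nonzero $\beta\in C_c^\infty(0,1/4)$ with $\beta\ge0$. Fix also $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For an interval $I=[a,a+\ell)$, let $I^-$ and $I^+$ be its left and right halves, and put $\beta_I(\theta)=\beta((\theta-a)/\ell)$. For $v\in I^+$ define
$$\rho_{I,v}(\zeta)=m(\xi+v\eta)\,\beta_I(\theta)\,1_{\eta>0}.$$
On its support, $\xi+v\eta\approx|I|\eta$. Consequently:
$$\text{if }0\in I\text{ and }v\in I^+,\text{ then }\rho_{I,v}\text{ and }|I|\,\partial_v\rho_{I,v}\text{ are of type }|I|.\tag{11}$$
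A shear translates $\theta$, $v$ and $I$ simultaneously, so we are free to choose the origin of the slope axis.

A *chain* is a sequence $\mathcal C=(I_0,\dots,I_M)$ in which each interval is a half of the preceding one. Its *exits* are the halves of its members that do not themselves belong to $\mathcal C$. The exits partition $I_0$. Put
$$\sigma_{\mathcal C,v}=\sum_{I\in\mathcal C:\ v\in I^+}\rho_{I,v}.$$

**Lemma 4.** *If a finite set $V'$ is covered by $L$ exits of $\mathcal C$, then for $2\le p<\infty$,*
$$\Big\|\max_{v\in V'}\sup_{s>0}|P_{v,s}\sigma_{\mathcal C,v}(D)f|\Big\|_p\lesssim p^C\sqrt{\log2L}\,\|f\|_p .$$

*Proof.* Take $0$ to be the midpoint of $I_M$, and write $\sigma_v=\sigma_{\mathcal C,v}$.

We first remove $P_{v,s}$. Let $v$ lie in an exit $E$ with left endpoint $a_E$. Then $\theta<a_E$ on the support of $\sigma_v$. On this support, $P_{v,s}$ equals $P_{a_E,s}$ composed with a vertical Poisson average.

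Each $a_E$ is either $0$ or an endpoint of some $I_j$. Whenever the left or right endpoint changes along the chain, its distance to $0$ is at least halved. So the nonzero $a_E$ lie in two lacunary sequences. By Nagel, Stein and Wainger [15], the maximal averaging operator along these slopes is bounded on $L^2$, and hence on every $L^p$ with $p\ge2$, with an absolute constant. It therefore suffices to bound $\max_{v\in V'}|\sigma_v(D)f|$.

Suppose that $E$ is a half of $I_j$ and $v\in E$. For $i<j$ we have $v\in I_i^+$ exactly when $0\in I_i^+$. For $i>j$ we have $v\notin I_i$. Write $\sum'$ for a sum restricted to those $i$ with $0\in I_i^+$. Then
$$\sigma_v={\sum_{i<j}}'\rho_{I_i,0}+{\sum_{i<j}}'(\rho_{I_i,v}-\rho_{I_i,0})+1_{I_j^+}(v)\rho_{I_j,v}.$$
By (11), the last term is of type $|I_j|$, and the $i$th difference is $2^{i-j}$ times a symbol of type $|I_i|$.

The symbol $\rho_{I_i,0}$ is supported where $|I_i|/4\le|\theta|\le|I_i|$. With $\chi_j=\chi(\theta/|I_j|)1_{\eta>0}$, which is of type $|I_j|$, the first sum therefore equals
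$$\sigma_0-\chi_j\sigma_0+\chi_j{\sum_{j-2\le i<j}}'\rho_{I_i,0}.$$
Also, on $E$, the symbol $|E|\partial_v\sigma_v$ is a sum over $i\le j$ of $2^{i-j}$ times symbols of type $|I_i|$. By (10), uniformly in $E$ and $v\in E$,
$$|\sigma_v(D)\Delta_kf|+|E|\,|\partial_v\sigma_v(D)\Delta_kf|\lesssim\mathbf M\Delta_kf+\mathbf M\Delta_k\sigma_0(D)f .\tag{12}$$

We have $|\partial_\xi^i\partial_\eta^j\sigma_0|\lesssim|\xi|^{-i}|\eta|^{-j}$, so $\sigma_0$ is a Marcinkiewicz multiplier. The right side of (12) thus has $L^p(\ell^2_k)$ norm $O(p^C\|f\|_p)$. Finally, for $v\in E$,
$$|\sigma_v(D)f|\le|\sigma_{a_E}(D)f|+\int_0^1|E|\,\big|(\partial_v\sigma)_{a_E+t|E|}(D)f\big|\,dt .$$
Take the maximum over the $L$ exits. Apply Lemma 3 and (12) to the first term, and to the integrand for each fixed $t$. ∎

**Lemma 5.** *Let $\omega$ be an interval, let $V$ be finite, and let $\mathcal I$ be a family of at most $L$ intervals $I$ with $\omega\subset I^-$. Then, for $h\in\mathcal S_{\Sigma_\omega}$,*
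$$\Big\|\max_{I\in\mathcal I}\max_{v\in V\cap I^+}\sup_{s>0}|P_{v,s}\rho_{I,v}(D)h|\Big\|_1\lesssim\sqrt{\log2L}\,\|h\|_1 .$$

*Proof.* By a shear and a horizontal dilation we may take $\omega=[0,1)$. This replaces $m$ by a dilate with the same Mikhlin constants. Since $(1,v)\in\Sigma_\omega^*$, Lemma 2(a) allows us to remove $P_{v,s}$.

We may multiply all symbols by $\chi(\theta)$. As $|I|\ge1$, (11) shows that $\chi\rho_{I,v}$ and $|I|\chi\,\partial_v\rho_{I,v}$ are of type $1$. By the fundamental theorem of calculus in $v$, as above, it suffices to prove
$$\big\|\max_{j\le L}|b_j(D)h|\big\|_1\lesssim\sqrt{\log2L}\,\|h\|_1$$
for symbols $b_1,\dots,b_L$ of type $1$.

By Lemma 3 and (10), the operator $(b_j(D))_j$ maps $L^2$ to $L^2(\ell_L^\infty)$ with norm $O(\sqrt{\log2L})$. The $b_j$ are Mikhlin symbols on $\mathbb R^2$, so the gradients of their kernels are uniformly $O(|z|^{-3})$. Testing on atoms shows that the operator maps $H^1(\mathbb R^2)$ to $L^1(\ell_L^\infty)$ with norm $O(\sqrt{\log2L})$.

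It remains to show that $\|h\|_{H^1}\lesssim\|h\|_1$. Multiply $e^{-\eta}$ by a smooth cutoff with bounded derivatives that equals $1$ on $\Sigma_\omega$ and is supported within distance $1$ of it. The product is the Fourier transform of a Schwartz function $\phi$ with $\int\phi=1$. Moreover,
$$t^{-2}\phi(\cdot/t)*h=h(\cdot+i(0,t)).$$
Lemma 2(a) and the maximal characterization of $H^1$ [17, Chapter III] finish the proof. ∎

## 5. Proof of Theorem B

Put $n=\lceil\log_2N\rceil$. By Lemma 1 it suffices to prove
$$\int_G\mathcal T_Uf\lesssim\sqrt n\,(\log n)^C|G|^{1/2}\|f\|_2 .\tag{13}$$

**Reductions.** After splitting $U$ into four arcs and rotating, its vectors have the form $\lambda_v(1,v)$ with $v\in V$ and $1/2\le\lambda_v\le1$. We have
$$m(\lambda_v\tau)=m(\tau)-\int_{\lambda_v}^1\tau m'(\lambda\tau)\,d\lambda,$$
and the integrands are uniformly Mikhlin. Hence we may assume $\lambda_v=1$.

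By splitting and reflecting, we may assume that $m$ vanishes on $(-\infty,0)$ and that $\hat f$ vanishes for $\eta<0$. By density we take $\hat f$ smooth and compactly supported in $\{\eta>0,\ \theta\notin V\}$.

**Averaging over dyadic grids.** Let $\mathcal D$ consist of the intervals $a+2^j\lambda[i,i+1)$ with $i\in\mathbb Z$ and $|j|\le J$. Here $\log_2\lambda$ is uniformly distributed in $[0,1)$, and then $a$ is uniformly distributed in $[0,2^J\lambda)$. We have
$$\mathbb E\sum_{I\in\mathcal D}\beta_I(\theta)1_{I^+}(v)=\frac1{\log2}\int_{2^{-J}}^{2^{J+1}}\gamma\Big(\frac{v-\theta}\ell\Big)\frac{d\ell}\ell,\qquad\gamma(t)=\int\beta(s)1_{[1/2,1)}(s+t)\,ds .$$
The function $\gamma$ is supported in $[1/4,1]$. So the right side vanishes for $v\le\theta$, and it equals a fixed positive constant for $2^{-J}\le v-\theta\le2^{J-1}$. For large $J$ it follows that
$$T_vf=c\,\mathbb E\sum_{I\in\mathcal D:\ v\in I^+}\rho_{I,v}(D)f\qquad(v\in V).$$
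It suffices to treat each grid, with constants independent of the grid and of $J$. We take $J$ so large that the shortest intervals contain at most one point of $V$.

**Decomposition into chains.** If $I\in\mathcal D$ meets $V$, define its *rank* by
$$r(I)=\lceil\log_2\#(V\cap I)\rceil\in\{0,\dots,n\}.$$
Give rank $-1$ to the halves of the shortest intervals.

An interval of rank $r\geq 0$ cannot contain two disjoint intervals of rank $r$. Hence the intervals of rank $r$ form chains $\mathcal C$ whose largest members $\omega_{\mathcal C}$ are pairwise disjoint. We write $r(\mathcal C)=r$.

An exit $E$ of $\mathcal C$ that meets $V$ has *drop* $r(\mathcal C)-r(E)\in[1,n+1]$. For a power of two $d\le n+1$, let $V_{\mathcal C}^d$ be the set of points of $V$ lying in exits of $\mathcal C$ with drop in $[d,2d)$. We record two facts.

1. *The set $V_{\mathcal C}^d$ meets at most $4^d$ exits.* Each such exit contains more than $2^{r(\mathcal C)-2d}$ points of $V$, whereas $\omega_{\mathcal C}$ contains at most $2^{r(\mathcal C)}$.
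2. *Each $v\in V$ lies in at most $(n+1)/d$ of the sets $V_{\mathcal C}^d$.* The successive drops along the intervals containing $v$ add up to at most $n+1$.

We have
$$\sum_{I\in\mathcal D:\ v\in I^+}\rho_{I,v}=\sum_d\ \sum_{\mathcal C:\ v\in V_{\mathcal C}^d}\sigma_{\mathcal C,v}.$$
There are $O(\log n)$ values of $d$, so we may fix one of them.

**Linearization.** Choose $v(z)$, $s(z)$ and $|g|\le1_G$ as in Section 3. Put $G_{\mathcal C}=\{z\in G:v(z)\in V_{\mathcal C}^d\}$, and define $\Phi_{\mathcal C}\in L^2$ by
$$\langle f,\Phi_{\mathcal C}\rangle=\int_{G_{\mathcal C}}g(z)\,P_{v(z),s(z)}\sigma_{\mathcal C,v(z)}(D)f(z)\,dz\qquad(f\in L^2).$$
To prove (13) it suffices to show that
$$\Big\|\sum_{\mathcal C}\Phi_{\mathcal C}\Big\|_2^2\lesssim n(\log n)^C|G|.\tag{14}$$

By the two facts above and Lemma 4, for $2\le p<\infty$,
$$\|\Phi_{\mathcal C}\|_{p'}\lesssim p^C\sqrt d\,|G_{\mathcal C}|^{1/p'},\qquad\sum_{\mathcal C}|G_{\mathcal C}|\le\frac{n+1}d|G|.\tag{15}$$
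Also $\Phi_{\mathcal C}=Q_{\omega_{\mathcal C}}\Phi_{\mathcal C}$, so chains of equal rank give orthogonal functions. Put
$$\Phi_r=\sum_{r(\mathcal C)=r}\Phi_{\mathcal C},\qquad\Psi_{\mathcal C}=Q_{\omega_{\mathcal C}}\sum_{r>r(\mathcal C)}\Phi_r .$$
Taking $p=2$ in (15) gives $\sum_r\|\Phi_r\|_2^2\lesssim n|G|$. Therefore
$$\Big\|\sum_{\mathcal C}\Phi_{\mathcal C}\Big\|_2^2\lesssim n|G|+\sum_{\mathcal C}|\langle\Psi_{\mathcal C},\Phi_{\mathcal C}\rangle|.\tag{16}$$
Orthogonality and Cauchy–Schwarz also give the crude estimate
$$\sum_{\mathcal C}\|\Psi_{\mathcal C}\|_2^2\le\sum_r\Big\|\sum_{r'>r}\Phi_{r'}\Big\|_2^2\lesssim n^3|G|.\tag{17}$$

**The cross terms.** Fix $\mathcal C$, write $\omega=\omega_{\mathcal C}$, and let $h\in\mathcal S_{\Sigma_\omega}$. Then
$$\langle h,\Psi_{\mathcal C}\rangle=\sum_{r(\mathcal C')>r(\mathcal C)}\ \sum_{I\in\mathcal C'}\int_{\{v(z)\in V_{\mathcal C'}^d\cap I^+\}}g(z)\,P_{v(z),s(z)}\rho_{I,v(z)}(D)h(z)\,dz .$$
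If a term is nonzero, then $I^-$ meets $\omega$. Since $I$ has larger rank than $\omega$, this forces $\omega\subset I^-$. The right halves of such intervals are pairwise disjoint, so each $z$ contributes to at most one nonzero term.

We count the intervals $I$ that occur. They contain $\omega$, so they lie in at most $n$ chains $\mathcal C'$, one of each rank. Within such a chain there are two possibilities:

- $I^+$ is an exit that meets $V_{\mathcal C'}^d$. This happens for at most $4^d$ intervals.
- $I^+\in\mathcal C'$, and $I^-$ is the unique exit containing $\omega$. This happens at most once.

So at most $n(4^d+1)$ intervals occur. Lemma 5 gives $|\langle h,\Psi_{\mathcal C}\rangle|\lesssim\sqrt{d\log n}\,\|h\|_1$, and Lemma 2(b) then gives
$$\|\Psi_{\mathcal C}\|_p\lesssim p^C\sqrt{d\log n}\,\|\Psi_{\mathcal C}\|_2^{2/p}.$$
Combining this with (15), (17) and Hölder's inequality, we find
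$$\begin{aligned}\sum_{\mathcal C}|\langle\Psi_{\mathcal C},\Phi_{\mathcal C}\rangle|&\lesssim p^Cd\sqrt{\log n}\,\Big(\sum_{\mathcal C}\|\Psi_{\mathcal C}\|_2^2\Big)^{1/p}\Big(\sum_{\mathcal C}|G_{\mathcal C}|\Big)^{1/p'}\\&\lesssim p^C\sqrt{\log n}\;n^{1+3/p}|G|.\end{aligned}$$
Choose $p=2+\log n$. With (16), this proves (14), and hence Theorem B. ∎
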